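\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ind}{\mathbf1}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\Fw}{F_{\mathrm w}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\TT}{\mathsf T}

\title[A coupled KP system for half-space growth]{Half-space KPZ growth:\\a coupled KP system with boundary conditions}
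\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the one-point distribution function of the half-space KPZ fixed point is a tau function of the coupled KP system of Hirota and Ohta, and that it satisfies three linear conditions at the wall. This holds for every real boundary parameter and every upper semicontinuous initial profile with a linear upper bound. We prove that the resulting boundary value problem determines the solution from its values at the wall. Consequently, the one-time laws of the height at the wall determine the initial profile. We also obtain a matrix equation for the multipoint distributions, and a Pfaff--Toda system with boundary conditions for half-space polynuclear growth.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
On the full line, the distribution functions of the basic solvable models in the Kardar--Parisi--Zhang (KPZ) class obey classical integrable equations. Quastel and Remenik~\cite{QR} proved that the one-point distribution of the KPZ fixed point~\cite{MQR21} is a tau function of the Kadomtsev--Petviashvili (KP) equation for every initial profile, and that the multipoint distributions are governed by matrix KP. For polynuclear growth (PNG), Matetski, Quastel, and Remenik~\cite{MQR} found the two-dimensional Toda lattice in the same role. Rodriguez~\cite{Rod} derived non-abelian Hirota--Miwa equations for further models, and Quastel and Rodriguez~\cite{QRod} recently proved that KP determines the one-point distributions. On a ring, KP solutions appear in work of Prolhac~\cite{Pro} and of Baik, Liu, and Silva~\cite{BLS}.

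Much less is known on the half-line. For droplet initial data, Baik and Rains~\cite{BR} described the law of the height at the wall through Painlev\'e~II and its Lax pair. Away from the wall, the droplet laws are Fredholm Pfaffians~\cite{SI,BBCS}, among them the orthogonal-to-unitary transition of Forrester, Nagao, and Honner~\cite{FNH}. Pfaffian formulas for general initial data are due to Zhang~\cite{Zha} for TASEP and the half-space KPZ fixed point, and to Chen and Zhang~\cite{CZ} for PNG. To our knowledge, no closed equation in time, position, and height was known for these distributions. It was also not known how the wall should enter such an equation.

This paper answers both questions. The KP equation fails in half-space. It is replaced by the coupled KP system~\cite{JM,HO}, in which the distribution function is accompanied by two further tau functions. The system does not contain the boundary parameter, and the wall imposes three linear boundary conditions. These conditions are complete: the law of the height at the wall determines the whole solution.

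\subsection{The half-space models}
\paragraph{\textbf{Polynuclear growth.}}
Fix $c\ge0$. Take Poisson points of intensity $2\,dt\,dx$ in $\{t,x>0\}$ and, independently, of intensity $c\,dt$ on the wall $x=0$. Let $h_0:[0,\infty)\to\mathbb Z\cup\{-\infty\}$ be upper semicontinuous and piecewise constant, with finitely many pieces in each bounded interval. The PNG height is
\[
 h(t,x)=\max_\pi\bigl\{h_0(\pi(0))+\#\{\text{Poisson points on the graph of }\pi\}\bigr\},
\]
where $\pi:[0,t]\to[0,\infty)$ ranges over the $1$-Lipschitz paths with $\pi(t)=x$.

\paragraph{\textbf{The KPZ fixed point.}}
Let $\UC$ be the set of upper semicontinuous functions $\fh_0:[0,\infty)\to[-\infty,\infty)$ with $\fh_0\not\equiv-\infty$ and $\fh_0(y)\le K(1+y)$ for some $K\ge0$. We write $\fh(t,x)$ for the half-space KPZ fixed point with boundary parameter $\rho\in\R$ started from $\fh_0$. We use two facts about it. The second also fixes our normalization of $\rho$.
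\begin{itemize}
\item[(F1)] (Dauvergne and Zhang~\cite{DZ}.) There is a random continuous function $\mathcal L(y;x,t)$ of $y,x\ge0$ and $t>0$ such that
$\fh(t,x)=\sup_{y\ge0}\{\fh_0(y)+\mathcal L(y;x,t)\}<\infty$.
As $t\downarrow0$, $\fh(t,\cdot)\to\fh_0$ in the local Hausdorff topology of hypographs.
\item[(F2)] (Chen~\cite{Che}.) Suppose that $\fh_0$ is finite only at $y_1,\ldots,y_N$. Run PNG with $c=1-\delta\rho$ from the profile equal to $\lfloor\delta^{-1}\fh_0(y_k)\rfloor$ at $\delta^{-2}y_k$ and to $-\infty$ elsewhere. As $\delta\downarrow0$, the finite-dimensional distributions of $x\mapsto\delta\,[h(\delta^{-3}t,\delta^{-2}x)-2\delta^{-3}t]$ converge to those of $\fh(t,\cdot)$.
\end{itemize}

\subsection{The coupled KP system}
Fix $t>0$, positions $0\le x_1<\cdots<x_n$, and heights $r_1,\ldots,r_n$. In either model, $F$ denotes the probability that the height at $(t,x_i)$ is at most $r_i$ for every $i$.

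\paragraph{\textbf{The PNG kernel.}}
On functions on $\mathbb Z$, put $\tau_\pm f(u)=f(u\pm1)$, $\nabla=\frac12(\tau_+-\tau_-)$, $\Delta=\tau_++\tau_--2I$, and $\Gamma=(I-c\tau_+)(I-c\tau_-)$. Define
\[
 S_{t,x}=e^{2t\nabla+x\Delta},\qquad
 H(u,v)=\tfrac12\sgn(v-u)\,c^{|u-v|-1},\qquad
 H^{-1}=2\sum_{k\ge0}\tau_-^{2k+1}\Gamma ,
\]
with $H(u,u)=0$. Let $X$ be the Markov process with generator $\Delta$, started from $z$ under $\E_z$, and let $\sigma=\inf\{y\ge0:X_y\le h_0(y)\}$. For $t>x$, set
\begin{equation}\label{eq:GT}
\begin{aligned}
 G^-(z,v)&=\E_z\bigl[(S_{t,-x-\sigma}H^{-1})(X_\sigma,v);\ \sigma\le t-x\bigr],
 &\quad T^-&=S_{t,-x}-\tfrac12HG^-,\\
 G^+(z,v)&=\E_z\bigl[S_{t,x-\sigma}(X_\sigma,v);\ \sigma\le t+x\bigr],
 &T^+&=HS_{t,x}-\tfrac12HG^+.
\end{aligned}
\end{equation}
A subscript $i$ on these kernels means $x=x_i$, and a star denotes the transpose. For $\alpha,\beta\in\{-,+\}$, taken in this order, define the skew kernel
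\begin{equation}\label{eq:kernel}
\begin{gathered}
 A_{ij}^{\alpha\beta}=\mathring A_{ij}^{\alpha\beta}
 +(G_i^\alpha)^*T_j^\beta-(T_i^\alpha)^*G_j^\beta,\\
 \mathring A_{ij}=\begin{pmatrix}0&\ind_{\{i<j\}}e^{(x_j-x_i)\Delta}\\
 -\ind_{\{j<i\}}e^{(x_i-x_j)\Delta}&-e^{(x_i+x_j)\Delta}H\end{pmatrix}.
\end{gathered}
\end{equation}
Let $J$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The theorem of Chen and Zhang~\cite[Theorem~1.1]{CZ} says that, for $t>x_n$ and all integers $r_i$,
\begin{equation}\label{eq:pf}
 F=\Pf(J+A),
\end{equation}
where the Fredholm Pfaffian is taken over $\{(i,u):u>r_i\}$. Our $A$ is their $JK$, with the strong Markov property applied at $\sigma$.

\paragraph{\textbf{The fixed point kernel.}}
On $\R$, put $\Delta=\partial^2$ and $H(u,v)=\frac12\sgn(v-u)e^{-\rho|u-v|}$. For any $\kappa>\max(|\rho|,|x|/t)$, let
\[
 S_{t,x}[q](z,v)=\frac1{2\pi i}\int_{\operatorname{Re}w=\kappa}q(w)\,e^{tw^3/3+xw^2+(z-v)w}\,dw ,
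\]
and define
\begin{equation}\label{eq:S}
\begin{gathered}
 S_{t,x}=S_{t,x}[1],\qquad
 S_{t,x}H^{-1}=S_{t,x}\Bigl[\frac{\rho^2-w^2}w\Bigr],\\
 HS_{t,x}=S_{t,x}\Bigl[\frac w{\rho^2-w^2}\Bigr]+\tfrac12e^{t\rho^3/3+x\rho^2+(z-v)\rho}.
\end{gathered}
\end{equation}
Now $X$ is a Brownian motion and $\sigma$ is its hitting time of the hypograph of $\fh_0$. Define $A$ by \eqref{eq:GT}--\eqref{eq:kernel}, with both events in \eqref{eq:GT} replaced by $\{\sigma<\infty\}$. This kernel appears as a formal limit in~\cite{CZ}, and the limit is studied in~\cite{Che}. We need it in the following form, which is proved in Appendix~\ref{sec:analytic}.

\begin{proposition}\label{prop:formula}
For $\rho\in\R$ and $\fh_0\in\UC$, the fixed point satisfies \eqref{eq:pf}. Moreover, $F$ is strictly positive, and it is continuous up to $x_1=0$.
\end{proposition}

\paragraph{\textbf{Fredholm minors.}}
Introduce anticommuting symbols $\psi_{i,\alpha}^{(k)}(u)$, called \emph{fields}. Their contractions are
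\[
 \bigl\langle\psi_{i,\alpha}^{(k)}(u)\,\psi_{j,\beta}^{(l)}(v)\bigr\rangle
 =\partial_u^k\partial_v^lA_{ij}^{\alpha\beta}(u,v),\qquad
 \langle p_1\cdots p_{2d}\rangle=\Pf\bigl(\langle p_lp_m\rangle\bigr)_{l,m=1}^{2d}.
\]
For an even polynomial $\Xi$ in the fields, define the \emph{minor}
\begin{equation}\label{eq:minor}
 [\Xi]=\sum_{d\ge0}\frac1{d!}\bigl\langle\Xi\,\Omega_0^d\bigr\rangle,\qquad
 \Omega_0=\sum_{i=1}^n\int_{r_i}^\infty\psi_{i,-}(u)\psi_{i,+}(u)\,du .
\end{equation}
Thus $[1]=F$. Derivatives are used only when $x_1>0$, in which case $A$ is smooth. For PNG, integrals from $r_i$ mean sums over the integers $u>r_i$.

For the fixed point with $n=1$, we have $F(t,x,r)=\PP(\fh(t,x)\le r)$. Its two companions are
\[
 U=[\psi_-(r)\psi_-'(r)],\qquad V=[\psi_+'(r)\psi_+(r)].
\]
With $\cN$ a standard Gaussian variable, put
\[
 \nu(x)=\frac1{\sqrt{8\pi x}}-\frac\rho2\,\E\,e^{-2\rho\sqrt x|\cN|},\qquad
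 \cA=\partial_t+\tfrac13\partial_r^3+\rho\,\partial_r^2+\rho^2\partial_r .
\]
Hirota derivatives are defined by $P(D)f\cdot g=P(\partial_y)\,f(\cdot+y)g(\cdot-y)|_{y=0}$.

\begin{theorem}\label{thm:main}
Let $\rho\in\R$ and $\fh_0\in\UC$. For $t,x>0$ and $r\in\R$,
\begin{equation}\label{eq:DKP}
\begin{aligned}
 (12D_tD_r+D_r^4+3D_x^2)\,F\cdot F&=24\,UV,\\
 (6D_t-D_r^3-3D_rD_x)\,U\cdot F&=0,\\
 (6D_t-D_r^3+3D_rD_x)\,V\cdot F&=0.
\end{aligned}
\end{equation}
Let $\Fw(t,r)=\PP(\fh(t,0)\le r)$. As $x\downarrow0$,
\begin{equation}\label{eq:BC}
 \partial_xF\to-(\partial_r^2+2\rho\,\partial_r)\Fw,\qquad
 U\to2\cA\Fw,\qquad
 V-\nu F\to-\tfrac12\partial_r\Fw .
\end{equation}
\end{theorem}

With zero on its right side, the first equation in \eqref{eq:DKP} would be the KP equation of~\cite{QR}. The first condition in \eqref{eq:BC} says that $\partial_x\E f(\fh(t,x))|_{x=0}=\E(2\rho f'-f'')(\fh(t,0))$ for $f\in C_c^\infty(\R)$. It gives a precise meaning to the formal Neumann condition $\partial_x\fh=2\rho$.

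Call a triple $(F,U,V)$ \emph{admissible} if the functions $F$, $U$, and $V-\nu F$, written in terms of $s=\sqrt x$, have the following two properties. They extend to smooth functions of $(t,s,r)\in(0,\infty)\times\mathbb C\times\R$ that are entire in $s$. As $r\to+\infty$, they tend to $1$, $0$, and $0$, locally uniformly in $s$.

\begin{theorem}\label{thm:unique}
The triple of Theorem~\ref{thm:main} is admissible. It is the only admissible solution of \eqref{eq:DKP}--\eqref{eq:BC} with $F|_{x=0}=\Fw$.
\end{theorem}

\begin{corollary}\label{cor:wall}
Fix $\rho\in\R$.
\begin{enumerate}
\item For every $\fh_0\in\UC$, locally uniformly in $t>0$ and $r\in\R$,
\[
 F(t,x,r)=\Fw-x\,(\partial_r^2+2\rho\,\partial_r)\Fw+\frac{16}{3\sqrt{2\pi}}\,x^{3/2}\cA\Fw+O(x^2).
\]
\item If two profiles in $\UC$ give the same law of $\fh(t,0)$ for each $t>0$, then they are equal.
\item For $\rho=0$ and the droplet at the origin, $F$ does not satisfy the KP equation.
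\end{enumerate}
\end{corollary}

The analogue of (2) on the full line is false, because a profile and its mirror image give the same laws at the origin.

\paragraph{\textbf{The multipoint equation.}}
Let $\phi_k$ be the column of the $2n$ fields $\psi_{i,\alpha}^{(k)}(r_i)$. Let $\Sigma$ be the diagonal matrix with entry $\alpha\in\{-1,+1\}$ at $(i,\alpha)$. Put $\cD_r=\sum_i\partial_{r_i}$ and $\cD_x=\sum_i\partial_{x_i}$, and define the $2n\times2n$ matrices
\[
 Q=F^{-1}[\phi_0\phi_0^\TT]J,\qquad P=-F^{-1}[\phi_0\phi_1^\TT]J .
\]
A prime on these matrices denotes $\cD_r$, and $[\cdot\,,\cdot]$ is the commutator.

\begin{theorem}\label{thm:multi}
Let $\rho\in\R$, $\fh_0\in\UC$, and $x_1>0$. Then $\cD_r\log F=\frac12\tr Q$, and the pair $(Q,P)$ solves the closed equation $[\cD_x-L_2,\ \partial_t+\frac13L_3]=0$, where
\begin{align*}
 L_2&=\Sigma\cD_r^2+[\Sigma,Q]\cD_r+2\Sigma Q'+[\Sigma,P]+[\Sigma,Q]Q,\\
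 L_3&=\cD_r^3+3Q'\cD_r+3(Q''+P'+Q'Q).
\end{align*}
\end{theorem}

\paragraph{\textbf{The lattice equations.}}
For PNG with $n=1$ and $t>x$, we display the threshold as a superscript:
\[
 F^r=\PP(h(t,x)\le r),\qquad U^r=[\psi_-(r)\psi_-(r+1)],\qquad V^r=[\psi_+(r+1)\psi_+(r)].
\]
We use the coordinates $\xi=t+x$ and $\eta=t-x$. Derivatives in these coordinates are right derivatives.

\begin{theorem}\label{thm:png}
Let $c\ge0$, $0<\eta<\xi$, and $r\ge\max_{[0,\xi]}h_0$. Then the Pfaff--Toda equations hold:
\begin{equation}\label{eq:toda}
\begin{gathered}
 F^r\partial_\eta\partial_\xi F^r-\partial_\xi F^r\partial_\eta F^r=F^{r+1}F^{r-1}-(F^r)^2-U^rV^r,\\
 (D_\eta+2)\,U^{r+1}\cdot F^r+(D_\xi-2)\,U^r\cdot F^{r+1}=0,\\
 (D_\xi+2)\,V^{r+1}\cdot F^r+(D_\eta-2)\,V^r\cdot F^{r+1}=0.
\end{gathered}
\end{equation}
In the limit $\xi\downarrow\eta$,
\begin{equation}\label{eq:todaBC}
 \partial_\eta F^r=c\,(F^{r-1}-F^r),\qquad
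 U^r=2\,(c\,\partial_\xi F^r+F^{r+1}-F^r),\qquad
 V^r=\tfrac12F^{r-1}.
\end{equation}
\end{theorem}

For smaller $r$ we have $F^r=0$. For $t\le x$ the wall is not felt, and the full-space results of~\cite{MQR} apply.

\subsection{Proof strategy and main contributions}
Chen and Zhang~\cite{CZ} verify the Kolmogorov equation for \eqref{eq:pf} by means of three observations. A local change of the initial profile is a skew perturbation of rank two, along which a Pfaffian is affine. Triangularity removes the errors produced at the ends of the hitting intervals. Finally, the particular form of $H$ cancels the error produced at the wall.

We apply these ideas to the observation point in place of the initial profile. Moving that point changes the Pfaffian by a few rank-two terms located at the threshold, and this gives the bilinear equations. At the wall, the form of $H$ forces one linear relation among the threshold fields, and all three boundary conditions follow from it.

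The algebra of Section~\ref{sec:bulk} is classical in soliton theory. Gram-type Pfaffians solve coupled KP by Hirota and Ohta~\cite{HO}, and Kakei~\cite{Kak} obtained the system by the dressing method of Zakharov and Shabat~\cite{ZS}. See also~\cite{AvM} for orthogonal and symplectic matrix integrals and~\cite{Tak} for the Pfaff--Toda hierarchy. Reading an equation off the linear flows of a KPZ kernel is the method of~\cite{QR,MQR}. What is new is the identification of these systems with half-space growth, together with the boundary conditions, the uniqueness theorem, and their consequences. The main analytic difficulty is that $\mathring A$ becomes discontinuous at the wall. We overcome it with a second Pfaffian representation whose entries are entire in $\sqrt x$.

There are two limitations. Theorem~\ref{thm:unique} concerns data given at the wall, and we do not prove a half-space analogue of the uniqueness result of~\cite{QRod} for data at $t=0$. We also do not treat the limiting fixed point with $\rho=+\infty$, although Theorem~\ref{thm:png} covers all subcritical rates.

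\subsection{Outline of the paper}
Section~\ref{sec:bulk} derives the equations away from the wall. Section~\ref{sec:wall} proves admissibility and the boundary conditions. Section~\ref{sec:unique} proves uniqueness and Corollary~\ref{cor:wall}. Appendix~\ref{sec:analytic} contains the estimates that justify termwise differentiation of the minors, and the proof of Proposition~\ref{prop:formula}.

\subsection{AI Claim}
This paper, including its proofs, was written by an AI system.

\section{Bilinear equations away from the wall}\label{sec:bulk}
We first show that every derivative of a minor is again a minor. The equations then reduce to a single quadratic identity.

\subsection{Finite-rank increments}
\begin{lemma}\label{lem:wick}
In either model, any four fields satisfy
\begin{equation}\label{eq:wick}
 F\,[p_1p_2p_3p_4]=[p_1p_2][p_3p_4]-[p_1p_3][p_2p_4]+[p_1p_4][p_2p_3].
\end{equation}
\end{lemma}
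\begin{proof}
Replace the integrals in $\Omega_0$ by finite Riemann sums. Then $[p_1\cdots p_{2d}]$ is the Pfaffian of one finite skew matrix, bordered by the rows and columns of $p_1,\ldots,p_{2d}$. If this matrix is invertible, the quotient by $[1]$ is the Pfaffian of a Schur complement. Expanding a $4\times4$ Pfaffian gives \eqref{eq:wick}, and the singular case follows by continuity. The bounds \eqref{eq:weights} and \eqref{eq:hadamard} allow us to pass to the limit.
\end{proof}

For the fixed point, let $(\partial,k,M)$ be one of the three \emph{flows}
\[
 (\cD_r,1,I),\qquad(\cD_x,2,\Sigma),\qquad(\partial_t,3,-\tfrac13I).
\]
In each case $M^\TT J=(-1)^{k-1}JM$. Set $\partial\phi_l=M\phi_{l+k}$, and extend $\partial$ to products by the Leibniz rule.

\begin{lemma}\label{lem:flow}
Let $x_1>0$. For every even polynomial $\Xi$ in the entries of $\phi_0,\phi_1,\ldots$,
\begin{equation}\label{eq:flow}
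 \partial[\Xi]=[\partial\Xi]+[\Xi\,\partial\Omega_0],\qquad
 \partial\Omega_0:=-\frac12\sum_{l+m=k-1}(-1)^l\phi_l^\TT JM\phi_m .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:S}, the kernels $G^\pm(z,v)$ and $T^\pm(z,v)$ satisfy $\partial_t=-\frac13\partial_v^3$ and $\partial_x=\pm\partial_v^2$. The entries of $\mathring A$ depend on $u,v$ only through $u-v$, and they do not depend on $t$. The operator $\cD_x$ annihilates the mixed entries of $\mathring A$ and acts as $2\Delta$ on $\mathring A^{++}$. Hence the matrix $\hat A(u,v)=(A_{ij}(r_i+u,r_j+v))$ satisfies
\[
 \partial\hat A=M\,\partial_u^k\hat A+\partial_v^k\hat A\,M^\TT
\]
for all three flows. Thus $\partial$ acts on the terms of \eqref{eq:minor} as the derivation $\phi(u)\mapsto M\phi^{(k)}(u)$, where $\phi(u)=(\psi_{i,\alpha}(r_i+u))$. It sends $\Omega_0=\frac12\int_0^\infty\phi^\TT J\phi\,du$ to
\[
 \frac12\int_0^\infty\bigl(\phi^\TT JM\phi^{(k)}-(-1)^k(\phi^{(k)})^\TT JM\phi\bigr)\,du .
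\]
The integrand is the derivative of $\sum_{l+m=k-1}(-1)^l(\phi^{(l)})^\TT JM\phi^{(m)}$. There is no contribution from infinity, by \eqref{eq:weights}.
\end{proof}

\subsection{The one-point equations}
Take $n=1$, and write $a_k=\psi_-^{(k)}(r)$ and $b_k=\psi_+^{(k)}(r)$. Then $\partial_xa_k=-a_{k+2}$, $\partial_xb_k=b_{k+2}$, and
\begin{equation}\label{eq:increments}
 \partial_r\Omega_0=-a_0b_0,\qquad
 \partial_x\Omega_0=a_1b_0-a_0b_1,\qquad
 \partial_t\Omega_0=\tfrac13(a_2b_0-a_1b_1+a_0b_2).
\end{equation}

\begin{proposition}\label{prop:bulk}
The equations \eqref{eq:DKP} hold for $x>0$.
\end{proposition}
\begin{proof}
Abbreviate $(ij)=[a_ib_j]$ and $N=[a_1b_1a_0b_0]$, and let subscripts $t,x,r$ denote derivatives. A monomial with a repeated field vanishes. Lemma~\ref{lem:flow} therefore gives
\begin{equation}\label{eq:table}
\begin{aligned}
 F_r&=-(00),&F_{rr}&=-(10)-(01),\\
 F_x&=(10)-(01),&F_{rx}&=(20)-(02),\\
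 3F_t&=(20)-(11)+(02),\qquad&F_{rrr}&=-(20)-2(11)-(02).
\end{aligned}
\end{equation}
Differentiating once more, we obtain
\begin{align*}
 3F_{rt}&=(30)+(03)+N,\\
 F_{rrrr}&=-(30)-3(21)-3(12)-(03)+2N,\\
 F_{xx}&=-(30)+(21)+(12)-(03)+2N .
\end{align*}
Half of the left side of the first equation in \eqref{eq:DKP} is then
\[
 F(12F_{rt}+F_{rrrr}+3F_{xx})-4F_r(3F_t+F_{rrr})+3(F_{rr}^2-F_x^2)
 =12\bigl(FN-(00)(11)+(10)(01)\bigr).
\]
By \eqref{eq:wick}, $FN=(11)(00)+UV-(10)(01)$. This proves the first equation.

Next put $N'=[a_0a_1a_2b_0]$. Starting from $U=[a_0a_1]$, we find
\begin{align*}
 U_r&=[a_0a_2],&U_{rr}&=[a_1a_2]+[a_0a_3],\\
 U_x&=[a_1a_2]-[a_0a_3],&U_{rx}&=-[a_0a_4]-N',\\
 3U_t&=[a_1a_3]-[a_0a_4]+N',&U_{rrr}&=2[a_1a_3]+[a_0a_4]-N'.
\end{align*}
Hence $6U_t-U_{rrr}-3U_{rx}=6N'$. Identity \eqref{eq:wick} gives $FN'=U\,(20)-U_r\,(10)+(00)[a_1a_2]$. Using \eqref{eq:table} to express the right side through derivatives, we get
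\[
 F(6U_t-U_{rrr}-3U_{rx})
 =U(6F_t-F_{rrr}+3F_{rx})-3U_r(F_x-F_{rr})-3F_r(U_{rr}+U_x).
\]
This is the second equation. The differentiation rules are unchanged by the substitution $(a_k,b_k,\partial_x)\mapsto(b_k,-a_k,-\partial_x)$. This substitution sends $U$ to $-V$, and so gives the third equation.
\end{proof}

\subsection{The multipoint equation}
\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Lemma~\ref{lem:flow} gives $\cD_rF=-\frac12[\phi_0^\TT J\phi_0]=\frac12F\tr Q$. For $i,j\ge0$, let $Y_{ij}=F^{-1}[\phi_i\phi_j^\TT]$. For a constant matrix $B$, identity \eqref{eq:wick} yields
\[
 F^{-1}\bigl[\phi_i\phi_j^\TT\,(\phi_l^\TT B\phi_m)\bigr]-F^{-1}[\phi_l^\TT B\phi_m]\,Y_{ij}
 =Y_{il}BY_{mj}-Y_{im}B^\TT Y_{lj}.
\]
Insert this in \eqref{eq:flow} with $B=JM$. Since $B^\TT=(-1)^kB$, the two resulting sums are equal. For $Z_{ij}=(-1)^jY_{ij}J$ we obtain
\begin{equation}\label{eq:riccati}
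 \partial Z_{ij}=MZ_{i+k,j}-Z_{i,j+k}M-\sum_{l+m=k-1}Z_{il}MZ_{mj}.
\end{equation}

Consider the formal pseudodifferential operators $W_i=\cD_r^i-\sum_{j\ge0}Z_{ij}\cD_r^{-j-1}$. The case $k=1$ of \eqref{eq:riccati} says that $W_{i+1}=\cD_r\circ W_i+Z_{i0}W_0$. Thus each $W_i$ is a differential operator composed with $W_0$. The case $i=0$ says that
\[
 \partial W_0=MW_k-\sum_{l+m=k-1}Z_{0l}MW_m-W_0M\cD_r^k=LW_0-W_0M\cD_r^k
\]
for a differential operator $L$. The left side has negative order, so $L$ is determined by the nonnegative powers of $\cD_r$. Since $W_0=I-Q\cD_r^{-1}-P\cD_r^{-2}-\cdots$, comparing these powers gives $L=L_2$ for the $x$ flow and $L=-\frac13L_3$ for the $t$ flow. Therefore
\[
 \cD_x-L_2=W_0(\cD_x-\Sigma\cD_r^2)W_0^{-1},\qquad
 \partial_t+\tfrac13L_3=W_0(\partial_t+\tfrac13\cD_r^3)W_0^{-1}.
\]
These two operators commute.
\end{proof}

\subsection{The lattice equations}
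For PNG, write $a_k=\psi_-(r+k)$, $b_k=\psi_+(r+k)$, and again $(ij)=[a_ib_j]$. All minors below are taken at threshold $r$.

\begin{proposition}\label{prop:lattice}
Under the assumptions of Theorem~\ref{thm:png}, the equations \eqref{eq:toda} hold, and
\begin{equation}\label{eq:latticetable}
 F^{r-1}=F^r+(00),\quad F^{r+1}=F^r-(11),\quad
 \partial_\xi F^r=(10),\quad\partial_\eta F^r=(01).
\end{equation}
\end{proposition}
\begin{proof}
We first compute the derivatives of the kernel. Put $S^{\xi,\eta}=e^{\xi(\tau_+-I)-\eta(\tau_--I)}$, so that
\[
 S_{t,x-\sigma}=S^{\xi-\sigma,\eta+\sigma},\qquad
 S_{t,-x-\sigma}=S^{\eta-\sigma,\xi+\sigma},\qquad
 \mathring A^{++}=-(S^{\xi,\eta})^*HS^{\xi,\eta}.
\]
Increasing $\xi$ by $\epsilon$ adds the event $\{\xi<\sigma\le\xi+\epsilon\}$ to $G^+$. This event has probability $o(1)$. For small $\epsilon$, upper semicontinuity gives $X_\sigma\le r$ on it. The kernel $S^{0,\eta'}$ is lower triangular for every $\eta'$, so for $v>r$ the integrand is $O(\epsilon)$ there. Hence the moving endpoint does not contribute to $\partial_\xi G^+(z,v)$ when $v>r$. This is the endpoint cancellation of~\cite{CZ}. The same argument applies to $\partial_\eta G^-$, since $H^{-1}$ is lower triangular. The derivatives therefore act on the fields by
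\begin{align*}
 \partial_\xi a_k&=a_k-a_{k+1},&\partial_\eta b_k&=b_k-b_{k+1}&&(k\ge0),\\
 \partial_\eta a_k&=a_{k-1}-a_k,&\partial_\xi b_k&=b_{k-1}-b_k&&(k\ge1).
\end{align*}

The derivatives of $\Omega_0=\sum_{k\ge1}a_kb_k$ telescope to $\partial_\xi\Omega_0=a_1b_0$ and $\partial_\eta\Omega_0=a_0b_1$. Lowering the threshold by one multiplies $e^{\Omega_0}$ by $1+a_0b_0$, and raising it multiplies $e^{\Omega_0}$ by $1-a_1b_1$. This proves \eqref{eq:latticetable}. It also shows that $U^{r+1}=[a_1a_2]$ and $\partial_\xi F^{r+1}=(21)$.

Now $\partial_\eta\partial_\xi F^r=(00)-(11)+[a_1b_0a_0b_1]$, while \eqref{eq:wick} gives
\[
 F^r[a_1b_0a_0b_1]=(10)(01)-U^rV^r-(11)(00).
\]
These two identities prove the first equation. For the second, we have
\[
 \partial_\xi U^r=2U^r-[a_0a_2],\qquad
 \partial_\eta U^{r+1}=[a_0a_2]-2U^{r+1}+[a_0a_1a_2b_1],
\]
and $F^r[a_0a_1a_2b_1]=U^r\,(21)-[a_0a_2](11)+(01)\,U^{r+1}$. Hence
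\[
 F^r(\partial_\eta+2)U^{r+1}=F^{r+1}(2-\partial_\xi)U^r+U^r\partial_\xi F^{r+1}+U^{r+1}\partial_\eta F^r,
\]
as required. The substitution $(a_k,b_k,\xi,\eta)\mapsto(b_k,-a_k,\eta,\xi)$ gives the third equation.
\end{proof}

\section{Boundary conditions at the wall}\label{sec:wall}
Throughout this section $n=1$. The only nonzero entry of $\mathring A$ is then $\mathring A^{++}=-E$, where $E=e^{2x\Delta}H$. For the fixed point, this kernel develops a jump as $x\downarrow0$. We rewrite the minors so that $E$ is always integrated against entire functions.

\subsection{A second Pfaffian}
Regard $G_z=(G^-(z,\cdot),G^+(z,\cdot))$ and $T_z=(T^-(z,\cdot),T^+(z,\cdot))$ as pairs of functions $f=(f_-,f_+)$. For two such pairs, define the skew form
\[
 \Omega(f,g)=\int_r^\infty(f_-g_+-f_+g_-)\,du+\int_r^\infty\!\!\int_r^\infty f_-(u)E(u,v)g_-(v)\,du\,dv .
\]
For any skew form $\omega$, put
\[
 \Pi(\omega)=\sum_{d\ge0}\frac1{d!}\int\Pf\bigl(\omega(f_l,f_m)\bigr)_{l,m=1}^{2d}\,dz_1\cdots dz_d,
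 \qquad(f_{2k-1},f_{2k})=(G_{z_k},T_{z_k}).
\]
For linear functionals $p,q$, let $(p\wedge q)(f,g)=p(f)q(g)-p(g)q(f)$, and set
\[
 \{pq\}=\Pi(\Omega+p\wedge q)-\Pi(\Omega).
\]
A Pfaffian is affine along a skew direction of rank two, so $\{pq\}$ is bilinear and skew in $(p,q)$.

Finally, write $\tilde f(u)=f_+(u)+\int_r^\infty E(u,v)f_-(v)\,dv$. To each field $p$ we associate a functional $\tilde p$. For $p=\psi_-^{(k)}(u)$ it is $f\mapsto f_-^{(k)}(u)$, and for $p=\psi_+^{(k)}(u)$ it is $f\mapsto\tilde f^{(k)}(u)$.

\begin{lemma}\label{lem:dual}
Consider the fixed point with $x>0$, or PNG with $0\le x<t$. Then
\begin{equation}\label{eq:dual}
 F=\Pi(\Omega),\qquad[pq]=\{\tilde p\tilde q\}+\langle pq\rangle_\circ F,
\end{equation}
where $\langle pq\rangle_\circ$ is the contraction computed with $\mathring A$ in place of $A$.
\end{lemma}
\begin{proof}
Put $C=A-\mathring A=\int(G_z\otimes T_z-T_z\otimes G_z)\,dz$. If we multiply the measure $dz$ by $\lambda$, both sides of \eqref{eq:dual} become entire functions of $\lambda$, by the bounds in Appendix~\ref{sec:analytic}. Every field $\psi_-$ must be contracted through $C$. Thus each Taylor coefficient in $\lambda$ is a finite sum of absolutely convergent integrals, and we may compute with formal series.

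Expanding the Pfaffian of $C+\mathring A$ amounts to replacing $\psi_+$ by $\psi_++\zeta$. The fields $\psi$ then contract through $C$, we have $\langle\zeta(u)\zeta(v)\rangle=-E(u,v)$, and there are no cross contractions. The exponent $\Omega_0$ acquires the even term $Y=\int_r^\infty\psi_-\zeta\,du$. Contracting only the fields $\zeta$ gives
\[
 \langle Y^2\rangle_\zeta=\int_r^\infty\!\!\int_r^\infty\psi_-(u)E(u,v)\psi_-(v)\,du\,dv,\qquad
 \langle\zeta(u)Y\rangle_\zeta=\int_r^\infty E(u,v)\psi_-(v)\,dv .
\]
Summing over all pairings of the fields $\zeta$ therefore changes the exponent to $\Omega_0+\frac12\langle Y^2\rangle_\zeta$, which is the two-form $\Omega$. It also changes $pq$ to $\tilde p\tilde q+\langle pq\rangle_\circ$.

It remains to contract through $C$. De Bruijn's formula~\cite{dB} states that
\[
 \langle p_1\cdots p_{2d}\rangle_C=\frac1{d!}\int\det\bigl(p_l(f_m)\bigr)_{l,m=1}^{2d}\,dz_1\cdots dz_d .
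\]
The value of the form $\omega^d/d!$ on $(f_1,\ldots,f_{2d})$ is $\Pf(\omega(f_l,f_m))$. Hence $\langle e^\omega\rangle_C=\Pi(\omega)$. Since $e^{\Omega+\tilde p\wedge\tilde q}-e^\Omega=\tilde p\tilde q\,e^\Omega$, this proves \eqref{eq:dual}.
\end{proof}

\subsection{Regularity in the square root of the position}
Consider the fixed point, and let $x=s^2>0$. Write $H(y)=-\frac12\sgn(y)e^{-\rho|y|}$. Then $E(u,v)=E(u-v)$, where $E(y)=\E H(y+2s\cN)$. This function is odd and $E'(0)=-\nu$. Define
\[
 \cE_s(g)=\int_0^\infty E(y)g(y)\,dy,\qquad
 \beta_k(f)=f_+^{(k)}(r)-\cE_s\bigl(f_-^{(k)}(r+\cdot)\bigr).
\]
We write $a_k$ also for the functional $\tilde a_k$. Integration by parts gives $\tilde b_0=\beta_0$, $\tilde b_1=\beta_1$, and $\tilde b_2=\beta_2-\nu a_0$. Moreover, $\langle b_1b_0\rangle_\circ=\nu$. Lemma~\ref{lem:dual} therefore yields
\begin{equation}\label{eq:dualminors}
 U=\{a_0a_1\},\qquad V-\nu F=\{\beta_1\beta_0\},\qquad(0k)=\{a_0\beta_k\}\quad(k=0,1,2).
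\end{equation}

\begin{proposition}\label{prop:entire}
The function $F$ and the functions in \eqref{eq:dualminors} extend to smooth functions of $(t,s,r)$ that are entire in $s$. The triple $(F,U,V)$ is admissible.
\end{proposition}
\begin{proof}
Since $E$ is odd, the double integral in $\Omega(f,g)$ is $\cE_s$ applied to
\[
 y\longmapsto\int_r^\infty\bigl(f_-(v+y)g_-(v)-f_-(v)g_-(v+y)\bigr)\,dv .
\]
Thus $E$ occurs only through $\cE_s$. Put $\ell=2s|\cN|$. Averaging $H(y+\ell)$ and $H(y-\ell)$, and separating the range $y<\ell$, gives
\begin{equation}\label{eq:Es}
 \cE_s(g)=\frac12\,\E\Bigl[\int_0^\ell\cosh\bigl(\rho(\ell-y)\bigr)g(y)\,dy-\cosh(\rho\ell)\int_0^\infty e^{-\rho y}g(y)\,dy\Bigr].
\end{equation}
For entire $g$, the expression inside the expectation is entire in $s$.

Fix $L$, and apply Lemma~\ref{lem:bounds} with $\epsilon$ so small that the expectation in \eqref{eq:Es} converges uniformly for $|s|^2\le L$. Put $m(G_z)=e^{-(\theta+1)|z|}$ and $m(T_z)=e^{\theta|z|}$, with $\theta>|\rho|$ as in that lemma. For $r\ge-L$ we obtain
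\begin{gather*}
 |a_k(f)|+|(\beta_1+\rho\beta_0)(f)|\le Cm(f)e^{-\theta r},\qquad
 |\beta_k(f)|\le Cm(f)e^{|\rho|r},\\
 |\Omega(f,g)|\le Cm(f)m(g)e^{(|\rho|-\theta)r}.
\end{gather*}
The first bound uses that $\partial_r+\rho$ annihilates the exponential term in \eqref{eq:S}. All these quantities are holomorphic in $s$, and their derivatives in $t$ and $r$ obey the same bounds.

The product $m(G_z)m(T_z)=e^{-|z|}$ is integrable. By \eqref{eq:hadamard}, the series for $\Pi(\Omega)$, those in \eqref{eq:dualminors}, and all their derivatives converge locally uniformly. Finally, $\beta_1\wedge\beta_0=(\beta_1+\rho\beta_0)\wedge\beta_0$. Hence $F-1$, $U$, and $V-\nu F$ are all $O(e^{(|\rho|-\theta)r})$ as $r\to+\infty$.
\end{proof}

\subsection{The linear relation at the wall}
The next lemma is where the specific form of $H$ produces the boundary conditions.

\begin{lemma}\label{lem:relation}
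At $x=0$, the following identities hold on every pair $f\in\{G_z,T_z\}$. For the fixed point,
\begin{equation}\label{eq:relation}
 \beta_1=-\rho\beta_0+\tfrac12a_0,\qquad
 \beta_2=\rho^2\beta_0-\tfrac\rho2a_0+\tfrac12a_1 .
\end{equation}
For PNG, $\tilde b_1=c\,\tilde b_0+\frac12a_0$.
\end{lemma}
\begin{proof}
\emph{The fixed point.} In \eqref{eq:S}, the derivative $\partial_v$ multiplies the integrand by $-w$. Comparing the two components at $x=0$ gives $f_-'=f_+''-\rho^2f_+$. By \eqref{eq:Es},
\[
 \beta_0=f_+(r)+\frac12\int_0^\infty e^{-\rho y}f_-(r+y)\,dy,\qquad\beta_k=\partial_r^k\beta_0 .
\]
Thus $(\partial_r-\rho)\beta_0=(\partial_r-\rho)f_+-\frac12f_-$. It follows that $g=(\partial_r+\rho)\beta_0-\frac12f_-$ satisfies
\[
 (\partial_r-\rho)g=(f_+''-\rho^2f_+)-f_-'=0 .
\]
Since $g=O(e^{-\theta r})$ with $\theta>|\rho|$, we conclude that $g=0$. This is the first identity. The second follows by differentiating it in $r$.

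\emph{PNG.} The relations $\Gamma H=H\Gamma=\nabla$ and $H^{-1}\nabla=\Gamma$ give $\Gamma f_+=-\nabla f_-$ at $x=0$. The minus sign arises because $f$ is a function of the column variable. Since $E=H$ at the wall, $\Gamma\tilde f=-\nabla(f_-\ind_{(-\infty,r]})$. For $g=(I-c\tau_-)\tilde f$, this says
\[
 g(u)-c\,g(u+1)=\tfrac12f_-(r)\ind_{\{u=r+1\}},\qquad u\ge r+1 .
\]
The kernel $(I-c\tau_-)H$ vanishes at $(u,v)$ when $v\le u-2$. Also, $\tilde f$ has the form $g_1+Hg_2$, where $g_1$ and $g_2$ decay faster than any exponential at $+\infty$. Hence $g$ has the same decay. The recursion then forces $g(u)=0$ for $u\ge r+2$, so $g(r+1)=\frac12f_-(r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equations are Proposition~\ref{prop:bulk}. By Proposition~\ref{prop:entire}, we may set $s=0$ in \eqref{eq:dualminors} and in its derivatives in $r$. The value of $F$ there is $\Fw$, by Proposition~\ref{prop:formula}. Using \eqref{eq:relation} and $(00)=-F_r$, we get
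\[
 (01)=\rho F_r,\qquad(02)=-\rho^2F_r+\tfrac12U,\qquad V-\nu F=-\tfrac12F_r\qquad\text{at }s=0 .
\]
The last identity is the third condition in \eqref{eq:BC}. By \eqref{eq:table}, $F_x=-F_{rr}-2(01)$, which gives the first condition. The same table gives $6(02)=6F_t-F_{rrr}-3F_{rx}$. Inserting the first condition, we find $(02)=F_t+\frac13F_{rrr}+\rho F_{rr}$ at the wall. Hence $U=2\cA\Fw$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:png}]
The equations are Proposition~\ref{prop:lattice}. The kernels \eqref{eq:GT} are right continuous in $\xi$, so the minors converge as $\xi\downarrow\eta$. At the wall, $\langle b_1b_0\rangle_\circ=-H(r+1,r)=\frac12$. Lemmas~\ref{lem:dual} and~\ref{lem:relation} give
\[
 (01)=c\,(00),\qquad(11)=c\,(10)-\tfrac12U^r,\qquad V^r=\tfrac12(00)+\tfrac12F^r .
\]
By \eqref{eq:latticetable}, these are the conditions \eqref{eq:todaBC}.
\end{proof}

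\section{Uniqueness and identification of the initial profile}\label{sec:unique}
The boundary conditions supply the first Taylor coefficients in $s$. We show that the equations generate all the others.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Admissibility is Proposition~\ref{prop:entire}. Let $(F,U,V)$ now be any admissible solution with wall value $\Fw$. Since $\Fw>0$, near $s=0$ we may write
\[
 \varphi=\log F=\sum_{k\ge0}\varphi_ks^k,\qquad
 u=\frac UF=\sum_{k\ge0}u_ks^k,\qquad
 v=\frac VF=\sum_{k\ge-1}v_ks^k,
\]
with coefficients smooth in $(t,r)$. In these variables \eqref{eq:DKP} becomes
\begin{align}
 \varphi_{rt}+\tfrac1{12}\varphi_{rrrr}+\tfrac12\varphi_{rr}^2+\tfrac14\varphi_{xx}&=uv,\label{eq:phi}\\
 6u_t-u_{rrr}-6\varphi_{rr}u_r-3u_{rx}-6\varphi_{rx}u&=0,\label{eq:u}\\
 6v_t-v_{rrr}-6\varphi_{rr}v_r+3v_{rx}+6\varphi_{rx}v&=0,\label{eq:v}
\end{align}
where $\partial_x=(2s)^{-1}\partial_s$. Admissibility and Cauchy's formula fix the limits as $r\to+\infty$. Each $u_k$ tends to zero, and $v_k$ tends to the coefficient of $s^k$ in $\nu(s^2)$.

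The conditions \eqref{eq:BC} give $\varphi_1=0$ and $v_{-1}=(8\pi)^{-1/2}$. They also express $\varphi_0,\varphi_2,u_0,v_0$ through $\Fw$. Let $k\ge1$. Suppose that $\varphi_j$ is determined for $j\le k+1$, and that $u_j,v_j$ are determined for $j\le k-1$. We have just checked this for $k=1$. Take the coefficient of $s^{k-2}$ in each equation.
\begin{enumerate}
\item In \eqref{eq:phi}, the term $\frac14\varphi_{xx}$ contributes $\frac{k(k+2)}{16}\varphi_{k+2}$. The other terms involve only $\varphi_j,v_j$ with $j\le k-2$ and $u_j$ with $j\le k-1$.
\item In \eqref{eq:u}, the term $3u_{rx}$ contributes $\frac{3k}2\partial_ru_k$. The other terms involve only $u_j$ with $j\le k-2$ and $\varphi_j$ with $j\le k$.
\item In \eqref{eq:v}, the term $3v_{rx}$ contributes $\frac{3k}2\partial_rv_k$. The other terms involve only $v_j$ with $j\le k-2$ and $\varphi_j$ with $j\le k+1$.
\end{enumerate}
Hence $\varphi_{k+2}$, $\partial_ru_k$, and $\partial_rv_k$ are determined. The limits at $r=+\infty$ then determine $u_k$ and $v_k$. By induction, $\Fw$ determines every Taylor coefficient of $F$, $U$, and $V-\nu F$. These functions are entire in $s$, so the proof is complete.
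\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wall}]
(1) For $k=1$, the first step of the recursion reads $\frac3{16}\varphi_3=u_0v_{-1}$. Since $\varphi_1=0$, the coefficient of $s^3$ in $F$ is
\[
 \Fw\varphi_3=\frac{16}3\,\frac{2\cA\Fw}{\sqrt{8\pi}}=\frac{16}{3\sqrt{2\pi}}\cA\Fw .
\]
The coefficient of $s^2$ is given by \eqref{eq:BC}.

(2) By Theorem~\ref{thm:unique}, the two profiles give the same law of $\fh(t,x)$ for all $t>0$ and $x\ge0$. It suffices to show that $\fh(t,x)\to\fh_0(x)$ in probability as $t\downarrow0$. The upper bound follows from the convergence of hypographs in (F1). For the lower bound, we have $\fh(t,x)\ge\fh_0(x)+\mathcal L(x;x,t)$. In PNG started from a single point, keep only the paths that stay to the right of that point, and discard the wall nucleations. The resulting height at that point has the law of the droplet height at a wall with $c=0$. By~\cite{BR}, its rescaling converges in law to $t^{1/3}\chi$, where $\chi$ is a GSE Tracy--Widom variable. By (F2), $\mathcal L(x;x,t)$ stochastically dominates $t^{1/3}\chi$, which tends to zero.

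(3) In this case $\Fw(t,r)=\Phi(t^{-1/3}r)$, where $\Phi$ is the GOE Tracy--Widom distribution function~\cite{BR}. Suppose that $UV\equiv0$. Since $\sqrt x\,V\to\Fw/\sqrt{8\pi}>0$, the second condition in \eqref{eq:BC} gives $\cA\Fw=0$. This means $\Phi'''(y)=y\,\Phi'(y)$. Every nonzero real solution of Airy's equation changes sign, so $\Phi'$ cannot be a probability density. This is a contradiction.
\end{proof}

\appendix
\section{Analytic properties of the kernels}\label{sec:analytic}
We first estimate the fixed point kernels for complex positions and heights.

\begin{lemma}\label{lem:bounds}
Fix $\rho\in\R$, $K\ge0$, $L\ge1$, and $\epsilon>0$. For every sufficiently large $\theta$ there is a constant $C$ with the following property. If $\fh_0(y)\le K(1+y)$, then $G^\pm(z,v)$ and $T^\pm(z,v)$ are smooth in $t$ and entire in $(x,v)$. For $t\in[1/L,L]$, $|x|\le L$, $z\in\R$, and $v=u+y$ with $u\ge0$ and $y\in\mathbb C$,
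\begin{align*}
 |G^\pm(z,v)|&\le Ce^{-(\theta+1)|z|-\theta u+\epsilon|y|^2},\\
 |T^-(z,v)|+\bigl|T^+(z,v)-\tfrac12e^{t\rho^3/3+x\rho^2+(z-v)\rho}\bigr|&\le Ce^{\theta|z|-\theta u+\epsilon|y|^2}.
\end{align*}
Each derivative in $t$, $x$, and $v$ obeys the same bounds, with a different $C$.
\end{lemma}
\begin{proof}
Let $q$ be a polynomial multiple of one of the multipliers in \eqref{eq:S}; this covers all derivatives. On the event $\sigma\in[k,k+1)$, use the contour $w=\kappa+i\lambda$ with $\kappa=\theta+1+2(k+1)/t$. If $\theta\ge2L^2$, then $t\kappa-L-\sigma\ge t\kappa/2$. For real $b$, the real part of the exponent in $S_{t,\pm x-\sigma}[q](b,v)$ is therefore at most
\[
 \kappa^2\bigl(\tfrac13t\kappa-k+L\bigr)+(b-u)\kappa+\kappa|y|-\tfrac12t\kappa\lambda^2+(2L\kappa+|y|)|\lambda| .
\]
The last two terms sum to at most $-\frac14t\kappa\lambda^2+8L^2\kappa/t+2|y|^2/(t\kappa)$. Also $\kappa|y|\le\frac\epsilon2|y|^2+\kappa^2/(2\epsilon)$ and $\frac13t\kappa-k=-k/3+O(1)$. For $\theta\ge\max(4L/\epsilon,|\rho|+1)$ and some $\gamma>0$, it follows that
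\begin{equation}\label{eq:single}
 |S_{t,\pm x-\sigma}[q](b,v)|\le Ce^{-\gamma k^3+(b-u)\kappa+\epsilon|y|^2}.
\end{equation}
On this event $X_\sigma\le K(k+2)$. For $\mu=\pm(\theta+1)$, optional stopping of the positive martingale $e^{\mu X_y-\mu^2y}$ gives
\begin{equation}\label{eq:martingale}
 \E_z\bigl[e^{\kappa X_\sigma};\ k\le\sigma<k+1\bigr]\le e^{(\kappa-\mu)K(k+2)}\,e^{\mu z+\mu^2(k+1)} .
\end{equation}
Choose the sign of $\mu$ opposite to that of $z$, and sum over $k$. This proves the bound on $G^\pm$.

The same contour estimate with $\sigma=0$, $b=z$, and $\kappa=\theta$ bounds the free terms in $T^\pm$. The terms $HG^\pm$ are bounded using $|H(z,z')|\le e^{|\rho||z-z'|}$. All the integrals converge locally uniformly, which gives the stated regularity.
\end{proof}

\paragraph{\textbf{Convergence of the minors.}}
Put $w_{i,+}(u)=e^{(|\rho|+i)u}$ and $w_{i,-}(u)=e^{-(|\rho|+i+1)u}$. For $u,v$ bounded below,
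\begin{equation}\label{eq:weights}
 |A_{ij}^{\alpha\beta}(u,v)|\le Cw_{i,\alpha}(u)w_{j,\beta}(v),\qquad w_{i,-}(u)w_{i,+}(u)=e^{-u}.
\end{equation}
For $A-\mathring A$, this follows from Lemma~\ref{lem:bounds}. The entry $\mathring A^{++}$ is $O(e^{(|\rho|+1)|u-v|})$. For $i<j$, the heat kernel $\mathring A_{ij}^{-+}$ is $O(e^{-(|\rho|+i+1)(u-v)})$, which suffices because $j\ge i+1$. If $x_1>0$, each derivative of $A$ obeys the same bound. By Hadamard's inequality, a skew $2d\times2d$ matrix $B$ with $|B_{lm}|\le Cw_lw_m$ satisfies
\begin{equation}\label{eq:hadamard}
 |\Pf B|\le(2d)^{d/2}C^d\prod_lw_l .
\end{equation}
Hence the series \eqref{eq:minor} converge absolutely and locally uniformly. Each derivative costs only a polynomial factor in $d$, so they may be differentiated term by term.

For PNG at fixed parameters, Cauchy's estimate gives, for every $\theta>0$,
\[
 |S_{t,x}(z,v)|\le C_\theta e^{-\theta|z-v|},\qquad|(S_{t,x}H^{-1})(z,v)|\le C_\theta e^{\theta(z-v)} .
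\]
The hitting times in \eqref{eq:GT} are bounded. The argument of \eqref{eq:martingale} therefore gives $|G^\pm(z,v)|\le C_\theta e^{-\theta|z|-\theta v}$, and \eqref{eq:weights} holds with $\log\max(1,c)$ in place of $|\rho|$. These bounds also hold for the difference quotients in Proposition~\ref{prop:lattice}.

\begin{proof}[Proof of Proposition~\ref{prop:formula}]
\emph{1. Finitely many narrow wedges.}
Take the data and scaling of (F2). Write the lattice row variable as $z/\delta$ and the column variable as $2t\delta^{-3}+v/\delta$. In the Fourier integral for the lattice kernel $S_{\delta^{-3}t,\delta^{-2}y}$, substitute $\zeta=e^{\delta w}$ for the symbol of $\tau_+$. The kernel becomes
\[
 \frac\delta{2\pi i}\int_{\kappa-i\pi/\delta}^{\kappa+i\pi/\delta}e^{\Psi_\delta(w)+(z-v)w}\,dw,\qquad
 \Psi_\delta(w)=\frac{2t}{\delta^3}(\sinh\delta w-\delta w)+\frac{2y}{\delta^2}(\cosh\delta w-1).
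\]
Only finitely many values of $y$ occur. We have $\Psi_\delta(w)\to tw^3/3+yw^2$. For large fixed $\kappa$, small $\delta$, and some $\gamma>0$,
\[
 \operatorname{Re}\Psi_\delta(\kappa+i\lambda)-\Psi_\delta(\kappa)
 =-(1-\cos\delta\lambda)\Bigl(\frac{2t}{\delta^3}\sinh\delta\kappa+\frac{2y}{\delta^2}\cosh\delta\kappa\Bigr)\le-\gamma\lambda^2 .
\]
Multiplication by $H^{-1}$ inserts the factor
\[
 q_\delta(w)=\frac{2(1-c\zeta)(1-c/\zeta)}{\zeta-1/\zeta}.
\]
Multiplication by $H$ inserts $1/q_\delta$ and adds a term from the pole $\zeta=1/c$. That term is $\frac1{2c}e^{\Psi_\delta(w)+(z-v)w}$ at the point $w=-\delta^{-1}\log c$, which tends to $\rho$. On the contour,
\[
 q_\delta/\delta\to(\rho^2-w^2)/w,\qquad|q_\delta/\delta|\le C|w|^2,\qquad|\delta/q_\delta|\le C .
\]
Hence the lattice kernels $\delta^{-1}S$, $\delta^{-2}SH^{-1}$, and $HS$ converge locally uniformly to those in \eqref{eq:S}. Apart from the pole term, they are $O(e^{\kappa(z-v)})$ uniformly in $\delta$.

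For small $\delta$, both endpoints in \eqref{eq:GT} lie beyond the support of the initial profile. By the central limit theorem, the rescaled hitting time and position converge in law for all but at most one $z$. The exponential martingales of the walk give the analogue of \eqref{eq:martingale}, uniformly in $\delta$. Thus $\delta^{-2}G^-$, $\delta^{-1}G^+$, $\delta^{-1}T^-$, and $T^+$ converge for almost every $z$. They obey the exponential bounds of Lemma~\ref{lem:bounds} for real $v$ bounded below, with the pole term subtracted from $T^+$.

The same contour argument with $t=0$ treats the heat kernels in $\mathring A$. The entry $\mathring A^{++}$ is the expectation of $-H$ at a random walk increment. It converges for $u\ne v$ and is $O(e^{(|\rho|+1)|u-v|})$. Altogether, $\delta^{-2}A^{--}$, $\delta^{-1}A^{\mp\pm}$, and $A^{++}$ converge almost everywhere, and they satisfy \eqref{eq:weights} uniformly in $\delta$. The $d$-th term of the Pfaffian series contains $d$ fields $\psi_-$, so it is a Riemann sum. By \eqref{eq:hadamard} and dominated convergence, the lattice Pfaffians converge to the fixed point Pfaffian. The limit is continuous in $r_1,\ldots,r_n$, so (F2) gives \eqref{eq:pf}.

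\emph{2. General profiles.}
Choose points $(y_k,\fh_0(y_k))$ that are dense in the finite part of the graph of $\fh_0$. Let $\fh_0^N$ agree with $\fh_0$ at $y_1,\ldots,y_N$ and equal $-\infty$ elsewhere. By (F1), the corresponding heights increase to $\fh(t,x)$. Their distribution functions therefore decrease to $F$.

The corresponding hitting times $\sigma_N$ decrease and satisfy $\sigma_N\ge\sigma$. For rational $\ell>0$, the law of $\sup_{y\le\ell}(\fh_0(y)-X_y+z)$ does not depend on $z$, and it has at most countably many atoms. So for $z$ outside a countable set, almost surely $\sup_{y\le\ell}(\fh_0(y)-X_y)\ne0$ for all rational $\ell$. If $\sigma<\ell$, then $X$ lies strictly below $\fh_0$ at some $y\le\ell$. The same is then true at points $y_k$ arbitrarily close to $y$. Hence $\sigma_N\downarrow\sigma$. By \eqref{eq:single}, the kernels $G^\pm$ converge for almost every $z$. Lemma~\ref{lem:bounds} is uniform in $N$, so the Pfaffians converge, and \eqref{eq:pf} follows.

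\emph{3. Continuity and positivity.}
Continuity up to $x_1=0$ follows from \eqref{eq:weights} and dominated convergence. Now replace every $r_i$ by $r_i+r$, and shift the integration variables by $r$. This leaves $\mathring A$ unchanged, so Lemma~\ref{lem:bounds} shows that $F$ is entire in $r$. On the real line, $F$ is nonnegative and nondecreasing, and it tends to $1$. A real zero would force it to vanish on a half-line, and hence everywhere. Thus $F>0$.
\end{proof}

\end{document}
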